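\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{example}[theorem]{Example}

\newcommand{\SSS}{\mathcal S_3}
\newcommand{\G}{\mathcal G}
\newcommand{\p}{\mathbf p}
\newcommand{\NG}{\overline\Gamma}
\newcommand{\e}{\varepsilon}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}

\begin{document}

\title{The Three-Vertex Profile of Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a graph $G$, let $p_i(G)$ be the proportion of vertex triples that span exactly $i$ edges. We determine the set $\SSS$ of all possible limits of $(p_0(G),p_1(G),p_2(G),p_3(G))$ as the order of $G$ tends to infinity, thus solving a problem of Huang, Linial, Naves, Peled and Sudakov. One planar projection of this three-dimensional set is the edge--triangle region determined by Razborov.

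The main step is to find the minimum triangle density of a graph whose edge density and degree variance are both given. The argument uses no computer and includes a short proof of Razborov's theorem. As applications, we show that every linear extremal problem on $3$-vertex subgraph densities is asymptotically solved by a member of one explicit family of constructions, and that the validity of polynomial inequalities between these densities is decidable.
\end{abstract}

\section{Introduction}\label{se:intro}

All graphs in this paper are finite and simple. Given a graph $G$ with at least three vertices and $i\in\{0,1,2,3\}$, let $p_i(G)$ be the probability that a uniformly random $3$-subset of $V(G)$ spans exactly $i$ edges, and let $\p(G):=(p_0(G),\dots,p_3(G))$. The \emph{three-vertex profile} is the compact set
$$
\SSS:=\Big\{\lim_{n\to\infty}\p(G_n): |V(G_n)|\to\infty\mbox{ and the limit exists}\Big\}.
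$$
Knowing $\SSS$ is equivalent to knowing all asymptotic relations between the numbers of edges, two-edge paths and triangles in a dense graph.

Pikhurko, Slia\v can and Tyros~\cite{PST} studied the following general problem. One fixes a hereditary family $\G$ and a linear combination $\lambda(G)$ of the densities of $\kappa$-vertex induced subgraphs, and asks for the limit $\lambda(\G)$ of the maximum of $\lambda(G)$ over $n$-vertex graphs $G\in\G$. Their stability criteria apply once a flag algebra certificate has been found for the particular function $\lambda$. Now let $\G$ consist of all graphs. If $\kappa$ is part of the input, then the problem is undecidable by a result of Hatami and Norin~\cite{HN}. The first non-trivial value of $\kappa$ is~$3$, where
\begin{equation}\label{eq:lambda}
\lambda(G)=\sum_{i=0}^3\gamma_i\,p_i(G)\qquad\mbox{and}\qquad \lambda(\G)=\max_{\p\in\SSS}\ \sum_{i=0}^3\gamma_i\,p_i .
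\end{equation}
Thus $\SSS$ encodes all these problems at once, together with their non-linear and constrained versions.

Several classical theorems describe projections of $\SSS$. Goodman~\cite{Go} proved that $p_0+p_3\ge1/4$. For a given edge density, the largest number of triangles comes from the Kruskal--Katona theorem~\cite{Ka,Kr} and the largest number of two-edge paths was found by Ahlswede and Katona~\cite{AK}. The smallest number of triangles proved much harder. After partial results, including those of Bollob\'as~\cite{Bo} and Fisher~\cite{Fi}, it was determined by Razborov~\cite{Ra} using flag algebras. His theorem was extended to larger cliques by Nikiforov~\cite{Ni} and Reiher~\cite{Re}.

The set $\SSS$ is three-dimensional by a result of Erd\H os, Lov\'asz and Spencer~\cite{ELS}. The problem of describing it completely was posed by Huang, Linial, Naves, Peled and Sudakov~\cite{HLNPS}, who found its projection to the $(p_0,p_3)$-plane and its intersection with the plane $p_3=0$. The projections to the other coordinate planes were found by Glebov, Grzesik, Hu, Hubai, Kr\'al' and Volec~\cite{GGHHKV}. Very recently, Blekherman and Raymond~\cite{BR}, who studied the lower boundary of the profile of $K_2$, $K_p$ and $K_q$, remarked that they knew of no non-trivial three-dimensional graph profile that had been computed.

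In this paper we determine $\SSS$.

\subsection{Description of the profile}\label{se:description}

For a vector $\p=(p_0,\dots,p_3)$ whose entries sum to $1$, define
\begin{equation}\label{eq:rhonu}
\rho:=\frac{p_1+2p_2+3p_3}3\qquad\mbox{and}\qquad \nu:=p_3+\frac{p_2}3-\rho^2 .
\end{equation}
If $\p\in\SSS$, then $\rho$ is the limiting edge density and $\nu$ is the limiting variance of the normalised degree of a random vertex. Taking complements reverses $\p$, replaces $\rho$ by $1-\rho$ and preserves~$\nu$.

Our constructions are given by \emph{patterns}. A pattern consists of finitely many parts with non-negative sizes summing to $1$, and of an edge probability inside each part and between each two parts. It defines a random graph of any large order, with the edges chosen independently. By Chebyshev's inequality, the vector $\p(G)$ of this graph converges in probability. We call the limit the \emph{profile} of the pattern; it belongs to~$\SSS$. Two families of patterns are needed to state the result.

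\begin{example}[Few triangles]\label{ex:M}
Let $m\ge0$ be an integer, $0\le x\le 1/(m+1)$ and $0\le\pi\le1$. The pattern $M(m,x,\pi)$ has $m+2$ independent parts, $m$ of size $x$ and two of size $(1-mx)/2$. The last two parts are joined with probability $\pi$, and all other pairs of parts are joined completely.
\end{example}

Constructions of this form appear in \cite{BDLP,GGHHKV,Lo}. Given $\rho\in(0,1)$, let $m\ge0$ be the integer with
\begin{equation}\label{eq:m}
\frac m{m+1}\le\rho<\frac{m+1}{m+2}.
\end{equation}
The function $q(x):=(m+1)x^2+(1-(m+1)x)^2$ is an increasing bijection of $[\frac1{m+2},\frac1{m+1}]$ onto itself, and $q(x)\le x$ there. Let $x^*$ be the point of this interval with $q(x^*)=1-\rho$; thus $1-\rho\le x^*$. For $x\in[1-\rho,x^*]$, put
\begin{align*}
\nu_\rho(x)&:=\frac{mx\,(x-1+\rho)^2}{1-mx},\\
h_\rho(x)&:=3m\rho x-3m(m+1)x^2+m(m+1)(m+2)x^3 .
\end{align*}
These are the degree variance and the triangle density of $M(m,x,\pi)$ when $\pi$ is chosen to make the edge density equal to $\rho$, see Lemma~\ref{lm:M}. For $\nu\ge0$, define
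\begin{equation}\label{eq:tau}
\tau(\rho,\nu):=h_\rho(x),\quad\mbox{where $x\in[1-\rho,x^*]$ is largest with $\nu_\rho(x)\le\nu$.}
\end{equation}
Note that $\tau(\rho,\nu)=0$ if $\rho\le1/2$. If $\nu\ge\nu_\rho(x^*)$, then $\tau(\rho,\nu)=h_\rho(x^*)$ is Razborov's bound. For smaller $\nu$ it is strictly larger.

\begin{example}[Many triangles and independent triples]\label{ex:Q}
The pattern $Q(b,c)$ consists of a clique of size $b$ joined completely to an independent set of size $c$, and of a set of isolated vertices of size $1-b-c$.
\end{example}

This pattern has edge density $b^2+2bc$, while $p_0=(1-b)^3+3b(1-b-c)^2$ and $p_3=b^3+3b^2c$. If the edge density is $\rho$, then $b$ ranges over $[1-\sqrt{1-\rho},\sqrt\rho\,]$ and the last two quantities are, respectively,
$$
f_\rho(b):=(1-b)^3+\frac{3(2b-b^2-\rho)^2}{4b}\qquad\mbox{and}\qquad g_\rho(b):=\frac{b(3\rho-b^2)}2 .
$$
Let $D_\rho$ be the set of $(u,w)\in\mathbb R^2$ such that $u\le f_\rho(b)$ and $w\le g_\rho(b)$ for some $b$ in this range.

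The only points of $\SSS$ with $\rho\in\{0,1\}$ are $(1,0,0,0)$ and $(0,0,0,1)$. All other points are described by our main result.

\begin{theorem}[Three-Vertex Profile]\label{th:main}
Let $\p=(p_0,\dots,p_3)$ be a non-negative vector with sum $1$. Define $\rho$ and $\nu$ by~\eqref{eq:rhonu} and suppose that $0<\rho<1$. Then $\p\in\SSS$ if and only if all of the following conditions hold.
\begin{enumerate}
\item\label{it:var} $\nu\ge0$.
\item\label{it:lower} $p_3\ge\tau(\rho,\nu)$ and $p_0\ge\tau(1-\rho,\nu)$.
\item\label{it:upper} $(p_0,p_3)\in D_\rho$ or $(p_3,p_0)\in D_{1-\rho}$.
\end{enumerate}
\end{theorem}

The hardest part is the necessity of Condition~\ref{it:lower}. The bound $p_3\ge\tau(\rho,\nu)$ was known at the two ends of the range of $\nu$. For $\nu\ge\nu_\rho(x^*)$ it is Razborov's theorem~\cite{Ra}. For $\nu=0$ it concerns regular graphs; this case is covered by Lo~\cite{Lo} when $\rho\le3/4$, and for all $\rho$ it can be derived by applying to the complement the theorem of Chase~\cite{Ch} on triangles in graphs of given maximum degree. Our proof assumes none of these results.

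\subsection{Extremal problems on three vertices}

Theorem~\ref{th:main} shows that a single family of constructions solves every problem of the form~\eqref{eq:lambda}.

\begin{theorem}\label{th:linear}
For all reals $\gamma_0,\dots,\gamma_3$, the maximum in~\eqref{eq:lambda} is attained by the profile of some pattern $M(m,x,\pi)$ or of its complement. In particular, $\lambda(\G)$ is algebraic if each $\gamma_i$ is rational.
\end{theorem}

It also shows that the undecidability found in~\cite{HN} does not occur on three vertices, even for non-linear inequalities.

\begin{theorem}\label{th:decide}
There is an algorithm which, given a polynomial $P$ in four variables with rational coefficients, decides whether $P(\p)\ge0$ for all $\p\in\SSS$.
\end{theorem}

The necessity of Condition~\ref{it:lower} is proved in Sections~\ref{se:spectral} and~\ref{se:variance}, and that of Condition~\ref{it:upper} in Section~\ref{se:threshold}. The proof of Theorem~\ref{th:main} is completed in Section~\ref{se:realise}. Theorems~\ref{th:linear} and~\ref{th:decide} are derived in Section~\ref{se:applications}.

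\section{Notation and preliminaries}\label{se:prelim}

We write $z_+:=\max(z,0)$. For a vertex $v$ of a graph $G$ on $V$, let $\Gamma(v)$ be its neighbourhood and let $\NG(v):=V\setminus\Gamma(v)$; note that $v\in\NG(v)$. A sum over $v\sim z$ is taken over \emph{ordered} pairs of adjacent vertices.

A \emph{weighted graph} is a graph with a weight $\omega_v\ge0$ on each vertex~$v$. The weights need not sum to $1$. For $A\subseteq V$ and $f:V\to\mathbb R$, we abbreviate $\int_Af:=\sum_{v\in A}\omega_vf(v)$. Let $k_j(A)$ be the sum of $\omega_{v_1}\cdots\omega_{v_j}$ over all ordered $j$-tuples of pairwise adjacent vertices of~$A$. The \emph{degree} and the \emph{codegree} are
$$
d(v):=k_1(\Gamma(v))\qquad\mbox{and}\qquad d(v,z):=k_1(\Gamma(v)\cap\Gamma(z)).
$$
For an integer $m$, define
\begin{align*}
S_m(A)&:=2m\,k_1(A)-m(m+1)-k_2(A),\\
T_m(A)&:=3m\,k_2(A)-3m(m+1)\,k_1(A)+m(m+1)(m+2)-k_3(A).
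\end{align*}
In all this notation, we omit $A$ if $A=V$. The meaning of the last two quantities is as follows. Suppose that $G$ is the join of a weighted graph $H$ and $m$ independent sets, each of weight~$1$. Then direct substitution gives
\begin{equation}\label{eq:join}
S_m=-k_2(V(H))\qquad\mbox{and}\qquad T_m=-k_3(V(H)).
\end{equation}
Each of our lower bounds on the number of triangles will take the form $T_m\le0$.

Let $U$ be the operator given by $(Uf)(v):=\int_{\NG(v)}f$. It satisfies $\int g\,Uf=\int f\,Ug$. When $m$ is understood, we use throughout the notation
$$
\theta:=k_1-m-1,\qquad a:=1-U1,\qquad s(v):=S_m(\Gamma(v)).
$$
Thus $d=m+\theta+a$ and $\int Ua=\int a-\int a^2$. Both $T_m$ and $S_{m+1}$ are affine in each single weight, with
\begin{equation}\label{eq:partial}
\frac{\partial T_m}{\partial\omega_v}=3s(v)\qquad\mbox{and}\qquad \frac{\partial S_{m+1}}{\partial\omega_v}=2(m+1-d(v)).
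\end{equation}

\begin{lemma}\label{lm:identities}
For every weighted graph, integer $m$, set $A\subseteq V$ and vertex $w$, we have
\begin{align}
S_m(A)&=(k_1(A)-m)(m+1-k_1(A))-\int_A(1-U1_A),\label{eq:SA}\\
S_{m+1}&=\theta(1-\theta)-\int a,\label{eq:S}\\
\int s&=mS_{m+1}+T_m,\label{eq:ints}\\
s(w)&\le S_{m+1}+2(Ua)(w)-2\theta a(w),\label{eq:spoint}\\
T_m&\le T_{m-1}(\Gamma(w))+3(Us-s)(w)+3\sum_{\substack{v\sim z\\ v,z\in\NG(w)}}\omega_v\omega_z\,(d(v,z)-m).\label{eq:link}
\end{align}
\end{lemma}

\begin{proof}
Identity~\eqref{eq:SA} follows from $\int_AU1_A=k_1(A)^2-k_2(A)$. Taking $A=V$ and replacing $m$ by $m+1$ gives~\eqref{eq:S}. Both sides of~\eqref{eq:ints} are equal to $2mk_2-m(m+1)k_1-k_3$.

For the rest, let $B:=\NG(w)$. By inclusion--exclusion, $k_1(\Gamma(w))=k_1-k_1(B)$ and
\begin{align*}
k_2(\Gamma(w))&=k_2-2(Ud)(w)+k_2(B),\\
k_3(\Gamma(w))&=k_3-3\sum_{v\in B}\omega_v\,k_2(\Gamma(v))+3\sum_{\substack{v\sim z\\ v,z\in B}}\omega_v\omega_z\,d(v,z)-k_3(B).
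\end{align*}
We have $d=m+\theta+a$ and so $Ud=(m+\theta)(1-a)+Ua$. Hence the formula for $k_2(\Gamma(w))$ gives
$$
s(w)=S_{m+1}+2(Ua)(w)-2\theta a(w)-k_2(B),
$$
which implies~\eqref{eq:spoint}. The three formulas together give
$$
T_m(\Gamma(w))=T_m-3(Us)(w)+3\sum_{\substack{v\sim z\\ v,z\in B}}\omega_v\omega_z\,(m-d(v,z))+k_3(B).
$$
Since $T_{m-1}(\Gamma(w))=T_m(\Gamma(w))+3s(w)$ and $k_3(B)\ge0$, we obtain~\eqref{eq:link}.
\end{proof}

Call $\phi:V\to(0,\infty)$ a \emph{supersolution} if $U\phi\le\phi$ at every vertex. Its \emph{slack} is the function $\beta:=1-U\phi/\phi$, which takes values in $[0,1]$. A supersolution remains one if weights are decreased or vertices are deleted. Its existence is a spectral condition on the complement of $G$: it implies that no eigenvalue of $U$ exceeds~$1$.

\begin{lemma}\label{lm:slack}
If there is a supersolution with slack $\beta$, then for every integer $m$ and every $A\subseteq V$,
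$$
S_m(A)\le(k_1(A)-m)(m+1-k_1(A))-\int_A\beta .
$$
\end{lemma}

\begin{proof}
Let $\phi$ be the supersolution. Since $\phi(z)/\phi(v)+\phi(v)/\phi(z)\ge2$ for all $v$ and $z$, we have
$$
\int_AU1_A\le\sum_{v\in A}\ \sum_{z\in A\cap\NG(v)}\omega_v\omega_z\,\frac{\phi(z)}{\phi(v)}\le\int_A\frac{U\phi}\phi=\int_A(1-\beta).
$$
Now apply~\eqref{eq:SA}.
\end{proof}

The next lemma is our source of supersolutions.

\begin{lemma}\label{lm:perron}
Suppose that $V\ne\emptyset$, all weights are positive, and there is a real $c\le1$ such that $Ua>ca$ at every vertex. Then a supersolution exists.
\end{lemma}

\begin{proof}
By the Perron--Frobenius theorem, the spectral radius $\sigma$ of $U$ has an eigenfunction $\psi\ge0$ with $\int\psi=1$. Then $\int\psi a=1-\sigma$, and so
$$
0<\int\psi\,(Ua-ca)=(\sigma-c)(1-\sigma).
$$
Thus $\sigma<1$. The series $\phi:=\sum_{j\ge0}U^j1$ therefore converges, and it satisfies $\phi\ge1$ and $U\phi=\phi-1$.
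\end{proof}

Finally, we record the basic properties of Example~\ref{ex:M} and of the function $\tau$.

\begin{lemma}\label{lm:M}
Let $\rho\in(0,1)$, and define $m$ and $x^*$ as in Section~\ref{se:description}. For every $x\in[1-\rho,x^*]$ there is $\pi\in[0,1]$ such that $M(m,x,\pi)$ has edge density $\rho$, degree variance $\nu_\rho(x)$ and triangle density $h_\rho(x)$. Moreover, $\tau(\rho,\nu)\ge h_\rho(x^*)\ge0$, and $\tau$ is continuous on $(0,1)\times[0,\infty)$.
\end{lemma}

\begin{proof}
Let $y:=1-mx\ge x$. The edge density is $\rho$ exactly when $\pi y^2/2=y^2+mx^2-(1-\rho)$. Since $q(x)\le1-\rho\le x$, the right-hand side lies between $y(y-x)\ge0$ and $2x(y-x)\le y^2/2$. So a suitable $\pi$ exists. The triangle density is obtained from~\eqref{eq:join} after dividing all sizes by~$x$. The degree has mean $\rho$, equals $1-x$ on a set of size $mx$ and is constant elsewhere, so its variance is $\nu_\rho(x)$.

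We have $h_\rho'(x)=3m(q(x)-1+\rho)\le0$, which gives the inequality. As for continuity, $\tau$ vanishes if $m=0$. For a fixed $m\ge1$, the function $\nu_\rho(x)$ is continuous in $(\rho,x)$ and strictly increasing in $x$, so the point $x$ in~\eqref{eq:tau} depends continuously on $(\rho,\nu)$. If $\rho$ tends from either side to $1-1/r$ for an integer $r\ge2$, then $[1-\rho,x^*]$ shrinks to $\{1/r\}$ and $\tau(\rho,\nu)$ tends to $(r-1)(r-2)/r^2$ uniformly in~$\nu$.
\end{proof}

\section{Triangle bounds from a spectral condition}\label{se:spectral}

In this section we prove the following two theorems together. The second of them is Razborov's theorem~\cite{Ra}, stated in our normalisation.

\begin{theorem}[Spectral Bound]\label{th:spectral}
Let $m\ge-1$ be an integer. Suppose that a weighted graph satisfies $S_{m+1}\ge0$ and has a supersolution with slack $\beta$. Then
\begin{equation}\label{eq:Tplus}
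T_m+3\int\beta\,(d-m-1)_+\le0 .
\end{equation}
In particular, $T_m\le0$.
\end{theorem}

\begin{theorem}\label{th:razborov}
Let $m\ge0$ be an integer. If a weighted graph satisfies $0\le\theta\le1$ and $S_{m+1}=0$, then $T_m\le0$.
\end{theorem}

As in \cite{Ra,Ni,Re}, we take an extremal counterexample, vary its weights and apply induction to vertex neighbourhoods. Inequality~\eqref{eq:link} is related to the averaging over deleted closed neighbourhoods used by Chase~\cite{Ch} and by Chao and Dong~\cite{CD}. The new points are that we average~\eqref{eq:link} against a supersolution, and that the extra term in~\eqref{eq:Tplus} then pays for the edges whose codegree exceeds~$m$.

\begin{proof}[Proof of Theorems~\ref{th:spectral} and~\ref{th:razborov}]
We use induction on $m$. If $m=-1$, then $S_0=-k_2\ge0$, so there is no edge between vertices of positive weight and both terms in~\eqref{eq:Tplus} vanish. Let $m\ge0$ and assume that Theorem~\ref{th:spectral} holds for $m-1$.

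\begin{claim}\label{cl:average}
If a weighted graph with $k_1>0$ has a supersolution and $s(v)\ge0$ for every vertex $v$, then $T_m\le0$.
\end{claim}

\begin{proof}[Proof of Claim]
Let $\phi$ be a supersolution with slack $\beta$. Define the symmetric non-negative functions
$$
\xi(v,z):=(d(v,z)-m)_+\qquad\mbox{and}\qquad P(v,z):=\int_{\NG(v)\cap\NG(z)}\phi .
$$
Fix a vertex $w$ and consider the weighted graph induced by $\Gamma(w)$. The degree of $z$ in this graph is $d(w,z)$. The restriction of $\phi$ is a supersolution, whose slack at $z$ is $\beta(z)+P(w,z)/\phi(z)$. Also, $S_m(\Gamma(w))=s(w)\ge0$. Thus, by induction,
$$
T_{m-1}(\Gamma(w))\le-3\sum_{z\in\Gamma(w)}\omega_z\,\xi(w,z)\,\frac{P(w,z)}{\phi(z)} .
$$
Substitute this into~\eqref{eq:link}, multiply by $\omega_w\phi(w)$ and sum over~$w$. Since $v,z\in\NG(w)$ if and only if $w\in\NG(v)\cap\NG(z)$, we get
$$
\frac{T_m}3\int\phi\ \le\ \int s\,(U\phi-\phi)+\sum_{v\sim z}\omega_v\omega_z\,\xi(v,z)P(v,z)\left(1-\frac{\phi(v)}{\phi(z)}\right).
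$$
The first term on the right is non-positive because $s\ge0$. So is the second, as we see by combining the terms for $(v,z)$ and $(z,v)$. The claim follows since $\int\phi>0$.
\end{proof}

Let us prove Theorem~\ref{th:razborov} for $m$. Fix the underlying graph and maximise $T_m$ over the compact set of all weightings with $0\le\theta\le1$ and $S_{m+1}=0$. Suppose on the contrary that the maximum is positive. Take a maximiser and delete its vertices of weight zero. By \eqref{eq:ints}, \eqref{eq:spoint} and~\eqref{eq:S},
\begin{equation}\label{eq:crude}
0<T_m=\int s\le2(1-\theta)\int a-2\int a^2\le2\theta(1-\theta)^2 .
\end{equation}
Hence $0<\theta<1$. From $S_{m+1}=0$ we get
$$
\int(m+1-d)=(m+1)k_1-k_2=(m+1)(1-\theta)>0,
$$
so the gradient of $S_{m+1}$ is non-zero. By~\eqref{eq:partial}, there is a Lagrange multiplier $\mu$ such that
$$
s=\mu\,(m+1-d)=\mu\,(1-\theta-a)
$$
at every vertex. Integrating this and using~\eqref{eq:crude}, we see that $0<\mu\le2\theta(1-\theta)<1$. Now~\eqref{eq:spoint} gives $2Ua\ge s+2\theta a>(2\theta-\mu)a$. Thus a supersolution exists by Lemma~\ref{lm:perron}. Lemma~\ref{lm:slack}, applied to $\Gamma(v)$, shows that
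$$
\mu\,(m+1-d(v))=s(v)\le(d(v)-m)(m+1-d(v)).
$$
If $d(v)>m+1$, then this gives $\mu\ge d(v)-m>1$, which is false. So $d\le m+1$ and $s\ge0$ everywhere. By Claim~\ref{cl:average} we have $T_m\le0$, a contradiction.

It remains to prove Theorem~\ref{th:spectral} for $m$. Fix the graph and the supersolution $\phi$, and let $T^+$ denote the left-hand side of~\eqref{eq:Tplus}. Consider all weightings that are pointwise at most the given one and satisfy $S_{m+1}\ge0$. They form a compact set, $\phi$ is a supersolution for each of them, and $T^+$ (with $\beta$ and $d$ computed from the current weights) is continuous. Suppose on the contrary that the maximum of $T^+$ is positive. Take a maximiser and delete its vertices of weight zero.

Suppose that some vertex $v$ has $\delta:=d(v)-m-1>0$. Decrease $\omega_v$ by a small $\e>0$. By~\eqref{eq:partial}, this increases $S_{m+1}$. By~\eqref{eq:partial} and Lemma~\ref{lm:slack}, it increases $T_m$ by
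$$
-3\e s(v)\ge3\e\Big(\delta+\delta^2+\int_{\Gamma(v)}\beta\Big).
$$
No value of the slack decreases, while the degrees drop by $\e$ on $\Gamma(v)$ and are unchanged elsewhere. Since $\beta(v)\le1$, the second term of $T^+$ decreases by at most $3\e(\delta+\int_{\Gamma(v)}\beta)$. Thus $T^+$ strictly increases, which is impossible.

So $d\le m+1$ everywhere and $T_m=T^+>0$. By Lemma~\ref{lm:slack} we have $0\le S_{m+1}\le\theta(1-\theta)$, and so $0\le\theta\le1$. Theorem~\ref{th:razborov} now implies that $S_{m+1}>0$. Hence any one weight can be slightly decreased without violating the constraint, and the second term of $T^+$ stays zero when we do this. By maximality and~\eqref{eq:partial}, we have $s\ge0$ everywhere. Claim~\ref{cl:average} gives $T_m\le0$, the final contradiction.
\end{proof}

\section{Triangle bounds from the variance of degrees}\label{se:variance}

Small degree variance does not imply the spectral condition of Theorem~\ref{th:spectral}. We show, however, that the condition would hold in an extremal counterexample.

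\begin{theorem}[Variance Bound]\label{th:variance}
Let $m\ge0$ be an integer. Suppose that a weighted graph satisfies
\begin{equation}\label{eq:constraints}
0\le\theta\le1,\qquad S_{m+1}\ge0,\qquad \int a\ge0,\qquad \Phi:=\int a^2-\frac{(\int a)^2}{1+\theta}\le0 .
\end{equation}
Then $T_m\le0$.
\end{theorem}

\begin{proof}
As $T_0=-k_3$, we can assume that $m\ge1$. Fix the underlying graph and maximise $T_m$ over the compact set of weightings satisfying~\eqref{eq:constraints}. Suppose on the contrary that the maximum is positive. Take a maximiser and delete its vertices of weight zero. By Theorem~\ref{th:spectral}, we obtain a contradiction if we find a supersolution.

If $\int a=0$, then $\Phi\le0$ forces $a=0$ and the constant function $1$ is a supersolution. So assume that
$$
\alpha:=\frac1{1+\theta}\int a>0 .
$$
By Theorem~\ref{th:razborov} we have $S_{m+1}>0$, and then $0<\theta<1$ by~\eqref{eq:S}. Thus only the last constraint in~\eqref{eq:constraints} can be tight. It is indeed tight, since otherwise~\eqref{eq:partial} would give $s=0$, while $\int s>0$ by~\eqref{eq:ints}. Hence $\int a^2=(1+\theta)\alpha^2$.

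The derivative of $a(z)$ with respect to $\omega_v$ is $-1$ if $z\in\NG(v)$ and $0$ otherwise. So the derivatives of $\int a$ and $\int a^2$ are $2a(v)-1$ and $a(v)^2-2(Ua)(v)$, respectively. Therefore the gradient of $\Phi$, viewed as a function on $V$, is
$$
\Phi'=a^2-2Ua-4\alpha a+\alpha^2+2\alpha .
$$
Using $\int Ua=\int a-\int a^2$ and $k_1=m+1+\theta$, we find that $\int\Phi'=m(\alpha^2+2\alpha)>0$. In particular, $\Phi'\ne0$ and there is a Lagrange multiplier $\mu$ with $s=\mu\Phi'$. By integrating this equality and using~\eqref{eq:ints}, we get
$$
\mu(\alpha^2+2\alpha)=S_{m+1}+\frac{T_m}m>S_{m+1}.
$$
Thus $\mu>0$ and, by~\eqref{eq:spoint}, we have at every vertex that
$$
S_{m+1}+2Ua-2\theta a\ \ge\ s\ >\ S_{m+1}-2\mu\,Ua-4\mu\alpha a .
$$
In other words, $Ua>ca$, where $c:=(\theta-2\mu\alpha)/(1+\mu)<1$. Lemma~\ref{lm:perron} gives the required supersolution.
\end{proof}

\begin{corollary}\label{cr:lower}
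Every $\p\in\SSS$ with $0<\rho<1$ satisfies Conditions~\ref{it:var} and~\ref{it:lower} of Theorem~\ref{th:main}.
\end{corollary}

\begin{proof}
Give each vertex of an $n$-vertex graph $G$ weight $1/n$. Then $k_2$, $\int(d-k_2)^2$ and $k_3$ are within $O(1/n)$ of the values $\rho$, $\nu$ and $p_3$ of the vector $\p(G)$. This gives Condition~\ref{it:var}. By the continuity of $\tau$ and by taking complements, it remains to prove the following: if a weighted graph has $k_1=1$, $k_2=\rho\in(0,1)$, $\int(d-\rho)^2=\nu$ and $k_3=t$, then $t\ge\tau(\rho,\nu)$.

Let $m$ and $x$ be as in \eqref{eq:m} and~\eqref{eq:tau}, and divide all weights by~$x$. For the new weights, we have $1+\theta=(1-mx)/x\in[1,2]$ and
\begin{align*}
S_{m+1}&=\frac{1-\rho-q(x)}{x^2}\ge0, & T_m&=\frac{h_\rho(x)-t}{x^3},\\
\int a&=\frac{x-1+\rho}{x^2}\ge0, & \int a^2&=\frac{\nu+(x-1+\rho)^2}{x^3}.
\end{align*}
If $x=x^*$, then $S_{m+1}=0$ and Theorem~\ref{th:razborov} applies. If $x<x^*$, then $\nu=\nu_\rho(x)$ by the maximality of $x$. This says exactly that $\Phi=0$, so Theorem~\ref{th:variance} applies. In both cases $T_m\le0$, as desired.
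\end{proof}

\section{Maximising triangles and independent triples}\label{se:threshold}

Here we prove that Condition~\ref{it:upper} is necessary. The reduction to threshold graphs by shifting is standard; it was used in~\cite{HLNPS2} for the analogous problem in which the edge density is not prescribed.

Call $Z:[0,1]\to\mathbb R$ a \emph{zigzag} if $Z(0)=0$ and $Z$ is continuous and piecewise linear with slopes $\pm1$. Its \emph{pieces} are its finitely many maximal intervals of linearity. A zigzag defines a pattern whose parts are the pieces, two points $z<z'$ being adjacent exactly when $Z$ has slope $+1$ at~$z$. Let $A(z):=(z+Z(z))/2$ be the measure of the subset of $[0,z]$ where the slope is~$+1$. The pattern has $\rho=2\int_0^1(1-z)A'\,dz$ and $p_3=6\int_0^1(1-z)AA'\,dz$. Integration by parts and symmetry give
\begin{equation}\label{eq:zigzag}
\rho=\frac12+\int_0^1Z\,dz,\quad p_3=\frac34\int_0^1(z+Z)^2\,dz,\quad p_0=\frac34\int_0^1(z-Z)^2\,dz .
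\end{equation}

\begin{lemma}\label{lm:zigzag}
For every zigzag there is a zigzag with at most three pieces that has the same $\rho$ and at least as large $p_0$ and $p_3$.
\end{lemma}

\begin{proof}
In this proof, integrals are taken with respect to the Lebesgue measure on $[0,1]$. Consider all zigzags that have no more pieces than the given one and have the same values of $\int Z$ and $\int zZ$. By compactness, we can choose among them a zigzag $Z$ that maximises $\int Z^2$. By~\eqref{eq:zigzag}, it is enough to show that $Z$ has at most three pieces.

Suppose otherwise. Let $I_i=[z_i,z_{i+1}]$, $i=1,2,3$, be the last three pieces, so that $0<z_1<z_2<z_3<z_4=1$. Put $\e_i:=1$ if $z_i$ is a local maximum of $Z$, and $\e_i:=-1$ otherwise. For a small vector $\mathbf c=(c_1,c_2,c_3)$, let $Z_{\mathbf c}$ be the zigzag obtained by raising by $c_i$ the line that carries $Z$ on $I_i$, and moving the break points to the new intersections. Put $c_0:=0$. The function $Z_{\mathbf c}$ coincides with $Z+\sum_ic_i1_{I_i}$ except on an interval of length $|c_i-c_{i-1}|/2$ next to each $z_i$, $i\le 3$. There the two graphs enclose a triangle of area $(c_i-c_{i-1})^2/4$, with $Z_{\mathbf c}$ being the lower function if $\e_i=1$ and the upper one if $\e_i=-1$.

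The gradients of $\int Z_{\mathbf c}$ and $\int zZ_{\mathbf c}$ at $\mathbf c=0$ are $(\int_{I_i}1)_{i}$ and $(\int_{I_i}z)_{i}$, and they are linearly independent. By Lagrange multipliers, there is an affine function $\ell$ such that $Y:=Z-\ell$ has integral zero on each~$I_i$. Thus $Y$ vanishes at the midpoints of $I_1$, $I_2$ and $I_3$. Since $Z$ changes its slope between two consecutive midpoints, we have $|\ell'|<1$. So $Y$ rises and falls together with $Z$. As $Y(z_{i+1})=-Y(z_i)$, there is $H>0$ with $\e_iY(z_i)=H$ for $i=1,2,3$.

Let $r_i>0$ be the value of $|Y'|$ on $I_i$, and let $r_0$ be its value on the piece before~$I_1$. Then $r_{i-1}+r_i=2$ and $I_i$ has length $2H/r_i$. Consequently,
\begin{equation}\label{eq:second}
\int(Z_{\mathbf c}-\ell)^2-\int Y^2=H\sum_{i=1}^3\left(\frac{2c_i^2}{r_i}-\frac{(c_i-c_{i-1})^2}2\right)+O(\|\mathbf c\|^3).
\end{equation}
By the Cauchy--Schwarz inequality,
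$$
\frac{(c_i-c_{i-1})^2}2\le\frac{c_i^2}{r_i}+\frac{c_{i-1}^2}{r_{i-1}},
$$
and this is strict for the least $i$ with $c_i\ne0$. So the quadratic form in~\eqref{eq:second} is positive definite. By the Implicit Function Theorem, there are arbitrarily small $\mathbf c\ne0$ with $\int Z_{\mathbf c}=\int Z$ and $\int zZ_{\mathbf c}=\int zZ$. For these, the left-hand side of~\eqref{eq:second} equals $\int Z_{\mathbf c}^2-\int Z^2$ and is positive. This contradicts the choice of~$Z$.
\end{proof}

\begin{corollary}\label{cr:upper}
Every $\p\in\SSS$ with $0<\rho<1$ satisfies Condition~\ref{it:upper} of Theorem~\ref{th:main}.
\end{corollary}

\begin{proof}
Let $G$ be a graph of order $n$. Suppose that it has vertices $v,w$ such that neither of $X:=\Gamma(v)\setminus\{w\}$ and $Y:=\Gamma(w)\setminus\{v\}$ contains the other. Replace these two sets by $X\cup Y$ and $X\cap Y$. This preserves the number of edges and strictly increases the sum of the squared degrees. A triple containing both or neither of $v,w$ keeps its number of edges. A pair of other vertices lies inside at least as many of the sets $X\cup Y$, $X\cap Y$ as of the sets $X$, $Y$, and the same holds for the complements of these sets. Hence neither $p_3$ nor $p_0$ decreases.

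By repeating this step, we reach a graph $G'$ with no such pair $v,w$. This property is inherited by induced subgraphs. It also implies that there is a dominating or an isolated vertex. Indeed, let $v$ have maximum degree and let $z\ne v$ be a non-neighbour of $v$. If $z$ had a neighbour $w$, then the degree of $w$ would exceed that of~$v$. Thus the vertices of $G'$ can be ordered so that each is adjacent to all or to none of the later ones.

It follows that $\p(G')$ is within $O(1/n)$ of the profile of a zigzag. Apply Lemma~\ref{lm:zigzag} and let $n\to\infty$ along graphs with $\p(G)\to\p$. By compactness, we get a zigzag with at most three pieces whose edge density is $\rho$ and whose densities of independent triples and triangles are at least $p_0$ and~$p_3$. If we allow pieces of length zero, then its slopes are $(-1,+1,-1)$ or $(+1,-1,+1)$. So its pattern is some $Q(b,c)$ or the complement of one, which gives Condition~\ref{it:upper}.
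\end{proof}

\section{Realising all points of the profile}\label{se:realise}

In this section we finish the proof of Theorem~\ref{th:main}. Fix $\rho\in(0,1)$ and let $\Pi$ be the plane of all vectors $\p$ with sum $1$ and edge density~$\rho$. On $\Pi$ we have
\begin{equation}\label{eq:plane}
\begin{split}
p_1&=p_3-2p_0+2-3\rho=3(p_3+\rho-2\rho^2-2\nu),\\
p_2&=p_0-2p_3+3\rho-1 .
\end{split}
\end{equation}
Put $\eta:=p_3-\rho^3-3\rho\nu$. Each of $(p_0,p_3)$ and $(\nu,\eta)$ is a system of affine coordinates on~$\Pi$. Let $\Omega$ be the compact set of all non-negative $\p\in\Pi$ that satisfy Conditions~\ref{it:var}--\ref{it:upper}. By Corollaries~\ref{cr:lower} and~\ref{cr:upper}, we have $\SSS\cap\Pi\subseteq\Omega$. For the converse, we realise the boundary of $\Omega$ and then reach the other points by adding random noise.

\begin{lemma}\label{lm:noise}
If the point of $\Pi$ with coordinates $(\nu,\eta)$ belongs to $\SSS$, then so does the point with coordinates $(t^2\nu,t^3\eta)$, for every $t\in[0,1]$.
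\end{lemma}

\begin{proof}
Take a sequence of graphs that realises the first point. Let $X_{uv}$ be $1-\rho$ if $u\sim v$ and $-\rho$ otherwise. The averages of $X_{uv}$, $X_{uv}X_{uw}$ and $X_{uv}X_{uw}X_{vw}$ over distinct $u,v,w$ tend to $0$, $\nu$ and~$\eta$. Form a random graph by taking each pair $uv$ independently with probability $\rho+tX_{uv}$. By Chebyshev's inequality, the corresponding averages for the new graph tend in probability to $0$, $t^2\nu$ and $t^3\eta$.
\end{proof}

\begin{lemma}\label{lm:boundary}
Every boundary point $\p$ of $\Omega$ in the plane $\Pi$ belongs to $\SSS$.
\end{lemma}

\begin{proof}
Let $m$ and $x^*$ be as in Section~\ref{se:description}, and let $y:=1-mx^*$. Let $K$ be the complete multipartite pattern with part sizes $x_1=\dots=x_{m+1}=x^*$ and $x_{m+2}=y-x^*\le x^*$. It has edge density $\rho$ and $p_1=0$. By~\eqref{eq:join}, it has $p_3=h_\rho(x^*)$.

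Recall that $\tau$ is continuous and non-negative. So, up to taking complements (and replacing $\rho$ by $1-\rho$), one of the following four cases holds.\medskip

\noindent\textbf{Case I:} $p_3=\tau(\rho,\nu)$.\medskip

\noindent If $\nu\le\nu_\rho(x^*)$, then the point $x$ in~\eqref{eq:tau} satisfies $\nu_\rho(x)=\nu$, and $\p$ is the profile of some $M(m,x,\pi)$ by Lemma~\ref{lm:M}.

Otherwise, $\p$ lies on the line $p_3=h_\rho(x^*)$. By~\eqref{eq:plane} and $p_1\ge0$, it lies between the profile of the pattern $M(m,x^*,\pi)$ from Lemma~\ref{lm:M} and the profile of~$K$. These two profiles are then distinct, so $y>x^*$. For $z\in[y/2,x^*]$, give the last two parts of $M(m,x^*,\pi)$ sizes $z$ and $y-z$, and join them with probability
$$
\frac{x^*(y-x^*)}{z(y-z)}\le1 .
$$
This deforms $M(m,x^*,\pi)$ continuously into $K$. It preserves the edge density and, by~\eqref{eq:join}, the triangle density. Hence the whole segment between the two profiles lies in~$\SSS$.\medskip

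\noindent\textbf{Case II:} $\nu=0$.\medskip

\noindent By Condition~\ref{it:lower}, $\p$ lies on the segment of the $\eta$-axis whose ends satisfy $p_3=\tau(\rho,0)$ and $p_0=\tau(1-\rho,0)$. By Lemma~\ref{lm:M}, one end is the profile of a pattern from Example~\ref{ex:M} and the other is the profile of the complement of such a pattern. The point $\p$ lies between the origin and one of the ends, so Lemma~\ref{lm:noise} applies.\medskip

\noindent\textbf{Case III:} $(p_0,p_3)$ is a boundary point of $D_\rho$.\medskip

\noindent With $c:=(\rho-b^2)/(2b)$, we have $f_\rho'(b)=-3c^2$ and $g_\rho'(b)=3bc$. So, on the range of $b$, the function $f_\rho$ strictly decreases from $(1-\rho)^{3/2}$ and $g_\rho$ strictly increases to $\rho^{3/2}$. Take $b$ with $p_0\le f_\rho(b)$ and $p_3\le g_\rho(b)$. If both are equalities, then $\p$ is the profile of $Q(b,c)$. They cannot both be strict for any $b$, since $(p_0,p_3)$ is a boundary point.

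Suppose that $p_0=f_\rho(b)$ and $p_3<g_\rho(b)$. Then $b$ is the left end of its range, as otherwise a slightly smaller $b$ would make both inequalities strict. Here $Q(b,c)$ has no isolated vertices and so no triple with exactly one edge. By~\eqref{eq:plane} we get $p_1<0$, a contradiction. Likewise, if $p_0<f_\rho(b)$ and $p_3=g_\rho(b)$, then $b=\sqrt\rho$ and $c=0$. Here $Q(b,c)$ has no triple with exactly two edges, and we get $p_2<0$.\medskip

\noindent\textbf{Case IV:} $p_1=0$.\medskip

\noindent On this line, $p_3$ is an increasing function of $p_0$. We have $p_3\ge h_\rho(x^*)$ by Condition~\ref{it:lower}. Also, either alternative in Condition~\ref{it:upper} gives $p_0\le(1-\rho)^{3/2}$, by the monotonicity noted in Case~III. For $t\in[0,1]$, let
$$
x_1(t):=\sqrt{(1-t)x_1^2+t(1-\rho)}\qquad\mbox{and}\qquad x_i(t):=x_i\sqrt{1-t}\quad(i\ge2).
$$
Then $\sum_ix_i(t)^2=1-\rho$. Also, $\sum_ix_i(t)\le1$ because
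$$
x_1(t)-x_1=\frac{t\sum_{i\ge2}x_i^2}{x_1(t)+x_1}\le\frac t2\sum_{i\ge2}x_i\le\big(1-\sqrt{1-t}\,\big)\sum_{i\ge2}x_i .
$$
Take the join of independent sets of sizes $x_i(t)$ and a clique of size $1-\sum_ix_i(t)$. This pattern has edge density $\rho$ and $p_1=0$. It is $K$ for $t=0$, while for $t=1$ it has $p_0=(1-\rho)^{3/2}$. By continuity, its profile is $\p$ for some~$t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
It remains to show that every $\p\in\Omega$ belongs to $\SSS$. Let $(\nu,\eta)$ be its coordinates. The origin is realised by the binomial random graph of density $\rho$, so assume that $(\nu,\eta)\ne(0,0)$. As $\Omega$ is compact, there is a smallest $t\in(0,1]$ such that the point $(\nu/t^2,\eta/t^3)$ belongs to~$\Omega$. This point is on the boundary of $\Omega$, so it belongs to $\SSS$ by Lemma~\ref{lm:boundary}. By Lemma~\ref{lm:noise}, so does~$\p$.
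\end{proof}

\section{Applications of the main theorem}\label{se:applications}

\begin{proof}[Proof of Theorem~\ref{th:linear}]
Call a point \emph{basic} if it is the profile of some $M(m,x,\pi)$ or of its complement. The empty graph, the complete graph and the balanced complete $r$-partite pattern $M(r-1,1/r,0)$ all give basic points.

Up to an additive constant, the objective function is $up_0+vp_3+w\rho$ for some reals $u,v,w$, which we can assume are not all zero. Take a maximiser $\p\in\SSS$ that is an extreme point of the convex hull of $\SSS$. We show that $\p$ is basic. We can assume that $0<\rho<1$.

Suppose that $p_1=0$. By Case~IV above, $\p$ is a limit of profiles of complete multipartite patterns, since a clique can be approximated by many small independent parts. We use the argument of Bollob\'as~\cite{Bo}. On complete $r$-partite patterns, any linear function of the profile can be written as a symmetric polynomial in the part sizes $x_1,\dots,x_r$ that is affine in each of them. If all sizes but $x_i$ and $x_j$ are fixed, then it is an affine function of $x_ix_j$. So a maximiser with the fewest non-empty parts has all these parts equal. Therefore $\p$ lies in the convex hull of the compact set formed by the profiles of the balanced complete multipartite patterns and of the complete graph. Being extreme, $\p$ is basic.

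Suppose next that $p_1>0$ and $p_3=\tau(\rho,\nu)$. By Case~I, either $\p$ is basic or it is an inner point of a segment in $\SSS$, and the latter is impossible. If $\nu=0$, then $\p$ lies between two basic points by Case~II, and so it is basic.

By symmetry, we can now assume that $p_1,p_2>0$ and that all inequalities in Conditions~\ref{it:var} and~\ref{it:lower} are strict. By Theorem~\ref{th:main}, we stay in $\SSS$ if we slightly decrease either of the coordinates $p_0,p_3$ in the plane~$\Pi$. Hence $u,v\ge0$. Since $p_0<1-\rho$ and $p_3<\rho$, we have
$$
up_0+vp_3+w\rho\le(1-\rho)u+\rho(v+w)\le\max(u,v+w).
$$
The first inequality is strict unless $u=v=0$, and in that case the second one is strict. So the empty or the complete graph is better than $\p$, a contradiction.

Finally, if each $\gamma_i$ is rational, then for the optimal $m$ the number $\lambda(\G)$ is the maximum of a rational polynomial in $(x,\pi)$ over a rational rectangle. Thus it is algebraic.
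\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:decide}]
The two points with $\rho\in\{0,1\}$ can be checked directly. By taking complements, it is enough to decide whether $P$ is negative at some $\p\in\SSS$ with $1/2\le\rho<1$. In this range $\tau(1-\rho,\nu)=0$. So the only integer parameter in Conditions~\ref{it:var}--\ref{it:upper} is the number $m\ge1$ from~\eqref{eq:m}.

Let us treat $m$ as a real variable. The existence of a probability vector $\p$ that satisfies~\eqref{eq:m}, Conditions~\ref{it:var}--\ref{it:upper} and $P(\p)<0$ is a first-order statement over the reals with the single free variable~$m$. By Tarski's quantifier elimination~\cite{Ta}, the set of $m$ for which it holds is a finite union of points and intervals with algebraic ends, and this union can be computed. It remains to check whether it contains a positive integer.
\end{proof}

\section{Concluding Remarks}

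We have determined which density vectors occur, but not all graphs that realise the boundary of $\SSS$. On the part of the boundary where $p_3=h_\rho(x^*)$, these graphs were described by Pikhurko and Razborov~\cite{PR}. For $\nu<\nu_\rho(x^*)$, the bipartite graph in Example~\ref{ex:M} can be replaced by any regular triangle-free graph of the same degree without changing the profile. So a stability theorem for Condition~\ref{it:lower} has to allow a larger family than the blow-ups of one fixed graph considered in~\cite{PST}. It would be interesting to obtain such a theorem with a sharp bound on the edit distance.

Our results concern the family of all graphs. If a clique $K_l$ is forbidden, then already the case $\kappa=3$ includes Erd\H os' problem on the minimum number of independent triples, which is discussed in~\cite{PST} and is not addressed here. For $\kappa=4$, the profile encodes both the inducibility of the four-vertex path and the Ramsey multiplicity of $K_4$, and a full description seems to be far away. In view of Theorem~\ref{th:decide}, one may still ask whether polynomial inequalities between $4$-vertex subgraph densities are decidable.

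\begin{thebibliography}{99}\small

\bibitem{AK} R.~Ahlswede and G.~O.~H. Katona, \emph{Graphs with maximal number of adjacent pairs of edges}, Acta Math. Acad. Sci. Hungar. \textbf{32} (1978), 97--120.

\bibitem{BDLP} P.~Bennett, A.~Dudek, B.~Lidick\'y and O.~Pikhurko, \emph{Minimizing the number of 5-cycles in graphs with given edge-density}, Combin. Probab. Comput. \textbf{29} (2020), 44--67.

\bibitem{BR} G.~Blekherman and A.~Raymond, \emph{The lower boundary of the $\{K_2,K_p,K_q\}$-profile}, arXiv:2611.16140, 2026.

\bibitem{Bo} B.~Bollob\'as, \emph{On complete subgraphs of different orders}, Math. Proc. Cambridge Philos. Soc. \textbf{79} (1976), 19--24.

\bibitem{CD} T.-W. Chao and Z.~Dong, \emph{A simple proof of the Gan--Loh--Sudakov conjecture}, arXiv:2201.05181, 2022.

\bibitem{Ch} Z.~Chase, \emph{The maximum number of triangles in a graph of given maximum degree}, Adv. Comb. (2020), Paper No.~10.

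\bibitem{ELS} P.~Erd\H os, L.~Lov\'asz and J.~Spencer, \emph{Strong independence of graphcopy functions}, Graph Theory and Related Topics, Academic Press, 1979, 165--172.

\bibitem{Fi} D.~C. Fisher, \emph{Lower bounds on the number of triangles in a graph}, J. Graph Theory \textbf{13} (1989), 505--512.

\bibitem{GGHHKV} R.~Glebov, A.~Grzesik, P.~Hu, T.~Hubai, D.~Kr\'al' and J.~Volec, \emph{Densities of 3-vertex graphs}, arXiv:1610.02446, 2016.

\bibitem{Go} A.~W. Goodman, \emph{On sets of acquaintances and strangers at any party}, Amer. Math. Monthly \textbf{66} (1959), 778--783.

\bibitem{HN} H.~Hatami and S.~Norin, \emph{Undecidability of linear inequalities in graph homomorphism densities}, J. Amer. Math. Soc. \textbf{24} (2011), 547--565.

\bibitem{HLNPS} H.~Huang, N.~Linial, H.~Naves, Y.~Peled and B.~Sudakov, \emph{On the 3-local profiles of graphs}, J. Graph Theory \textbf{76} (2014), 236--248.

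\bibitem{HLNPS2} H.~Huang, N.~Linial, H.~Naves, Y.~Peled and B.~Sudakov, \emph{On the densities of cliques and independent sets in graphs}, Combinatorica \textbf{36} (2016), 493--512.

\bibitem{Ka} G.~O.~H. Katona, \emph{A theorem of finite sets}, Theory of Graphs (Tihany, 1966), Academic Press, 1968, 187--207.

\bibitem{Kr} J.~B. Kruskal, \emph{The number of simplices in a complex}, Mathematical Optimization Techniques, Univ. of California Press, 1963, 251--278.

\bibitem{Lo} A.~Lo, \emph{Cliques in graphs with bounded minimum degree}, Combin. Probab. Comput. \textbf{21} (2012), 457--482.

\bibitem{Ni} V.~Nikiforov, \emph{The number of cliques in graphs of given order and size}, Trans. Amer. Math. Soc. \textbf{363} (2011), 1599--1618.

\bibitem{PR} O.~Pikhurko and A.~Razborov, \emph{Asymptotic structure of graphs with the minimum number of triangles}, Combin. Probab. Comput. \textbf{26} (2017), 138--160.

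\bibitem{PST} O.~Pikhurko, J.~Slia\v can and K.~Tyros, \emph{Strong forms of stability from flag algebra calculations}, J. Combin. Theory Ser. B \textbf{135} (2019), 129--178; arXiv:1706.02612.

\bibitem{Ra} A.~Razborov, \emph{On the minimal density of triangles in graphs}, Combin. Probab. Comput. \textbf{17} (2008), 603--618.

\bibitem{Re} C.~Reiher, \emph{The clique density theorem}, Ann. of Math. \textbf{184} (2016), 683--707.

\bibitem{Ta} A.~Tarski, \emph{A Decision Method for Elementary Algebra and Geometry}, 2nd ed., Univ. of California Press, 1951.

\end{thebibliography}

\end{document}
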